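\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\bQ}{\overline Q}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\begin{document}

\title[Hydrodynamic limit of activated random walk]{The hydrodynamic limit of activated random walk via a Skorokhod embedding}
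\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that activated random walk has a hydrodynamic limit, in every dimension and for every sleep rate. Under diffusive scaling on the torus, the particle density converges to the solution of a one-phase problem of Stefan type. The temperature is the density of active particles, and the latent heat is the critical density of the model. In particular, the time-averaged activity has a limit at all but countably many densities, and it is strictly positive throughout the supercritical phase. The proof uses no information about invariant measures. It rests on a Skorokhod embedding which transports one particle configuration exactly onto another, at a cost given by the difference of their potentials.
\end{abstract}

\maketitle

\section{Introduction}

Activated random walk (ARW) is a conservative particle system with a transition between an absorbing and an active phase, and a basic model of self-organized criticality \cite{DRS,Rolla,LS}. Particles live on $\Z^d$ or on the discrete torus $\T_n=(\Z/n\Z)^d$, and are either active or asleep. Fix a sleep rate $\lambda\in(0,\infty)$. Each active particle acts at rate one. With probability $1/(1+\lambda)$ it jumps to a uniformly chosen neighbor; otherwise it falls asleep, provided it is alone. A sleeping particle wakes up when another particle arrives. This is the usual model, slowed down by the factor $1+\lambda$.

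On $\Z^d$ there is a critical density $\rho_c=\rho_c(d,\lambda)$ below which every site is eventually quiet, and above which no site is \cite{RS,RSZ}. The natural order parameter is the density $\Phi(\rho)$ of active particles sustained by the total density $\rho$. Since only active particles move, one expects the large-scale dynamics to be
\begin{equation}\tag{$St$}\label{St}
\p_t h=\cL\eta,\qquad \Phi(h)\le\eta\le\Phi(h+),\qquad \cL:=\frac{\Delta}{2d(1+\lambda)},
\end{equation}
where $h$ is the density of all particles and $\eta$ that of the active ones. If $\Phi$ vanishes exactly on $[0,\rho_c]$, this is a one-phase Stefan problem with \emph{enthalpy} $h$, \emph{temperature} $\eta$ and latent heat $\rho_c$. Equations of this form are used in the physics literature on conserved sandpiles; see for instance \cite{CDP}.

\medskip

The difficulty in deriving \eqref{St} is that the usual methods for hydrodynamic limits \cite{KL} rely on knowledge of the invariant measures, or on a coupling that preserves the order of configurations. ARW is not reversible, its configurations do not stay ordered, and its active invariant measures are neither explicit nor known to be unique. Stefan problems have been derived for related systems with explicit invariant measures, notably internal DLA, which is the case $\lambda=\infty$ \cite{GQ}, and the one-dimensional facilitated exclusion process \cite{BES}.

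For finite $\lambda$, the rigorous theory mostly concerns the outcome of stabilization, where the abelian property allows one to forget time. It is known that $0<\rho_c<1$ in all dimensions \cite{RS,ST,StT,HRR,AFG}. In dimension one, Hoffman, Johnson and Junge \cite{HJJ} identified $\rho_c$ with several other critical densities; see \cite{For,HJJM,JJM} for another proof and further developments, and \cite{RRS} for a law of large numbers in a model of mean-field type. To our knowledge, neither the hydrodynamic limit nor the existence of $\Phi$ has been established in any dimension.

\medskip

The purpose of this paper is to prove both. We use the viewpoint developed for the Stefan problem by Kim and Kim \cite{KK} and by Chu, Kim, Kim and Nam \cite{CKKN}. There the enthalpy is the sum of the moving and the stopped mass in a Skorokhod embedding. It is studied through its \emph{potential flow}, whose time derivative is the moving mass and which obeys a comparison principle. For ARW, the increment of the potential is, up to a martingale, the \emph{odometer}: the number of actions performed at each site. Odometers stay ordered even though configurations do not. Moreover, an embedding lets us place a fresh copy of the system just above or just below any given potential. This takes the place of local equilibrium.

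\subsection{Summary of main ideas and results}

Let $\T=(\R/\Z)^d$. We work under the following assumption.

\begin{assumption}\label{ass}
The configurations $\sigma_n:\T_n\to\N=\{0,1,\dots\}$ consist of active particles and satisfy $\sup_n n^{-d}\sum_x\sigma_n(x)^{d+1}<\infty$. The measures $n^{-d}\sum_x\sigma_n(x)\delta_{x/n}$ converge weakly to $\mu\,dx$, where $\mu\in L^\infty(\T)$.
\end{assumption}

By conditioning, this covers independent Poisson variables with a continuous profile of means. Write $\sigma_n(t,x)$ and $a_n(t,x)$ for the numbers of particles and of active particles at $x$ at time $t$.

\begin{theorem}[Hydrodynamic limit: Theorem \ref{thm:limit}]\label{main1}
Let $d\ge1$ and $\lambda\in(0,\infty)$. There is a non-decreasing, left-continuous function $\Phi:[0,\infty)\to[0,\infty)$, depending only on $d$ and $\lambda$, such that the following hold under Assumption \ref{ass} for every $T>0$.
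\begin{itemize}
\item[(a)] The problem \eqref{St} on $[0,T]\times\T$ with $h(0,\cdot)=\mu$ has a weak solution $(h,\eta)$, and $h$ is unique.
\item[(b)] For every $f\in C(\T)$, in probability,
\[
\sup_{t\le T}\Big|n^{-d}\sum_{x}\sigma_n(n^2t,x)f(x/n)-\int_\T h(t,\cdot)f\Big|\longrightarrow0 .
\]
\item[(c)] Every subsequential limit in law of $n^{-d}\sum_xa_n(n^2t,x)\,dt\otimes\delta_{x/n}$ has a density $\eta$ such that $(h,\eta)$ solves \eqref{St} almost surely.
\end{itemize}
\end{theorem}

\begin{theorem}[Order parameter: Theorems \ref{thm:Phi} and \ref{thm:limit}]\label{main2}
The function $\Phi$ has the following properties.
\begin{itemize}
\item[(a)] $\Phi(\rho)>0$ if and only if $\rho>\rho_c$. Moreover $\rho-1\le\Phi(\rho)\le\rho$.
\item[(b)] If $\mu\equiv\rho$ and $\Phi$ is continuous at $\rho$, then in probability
\[
\frac1{Tn^{d+2}}\int_0^{Tn^2}\sum_{x}a_n(t,x)\,dt\longrightarrow\Phi(\rho).
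\]
\item[(c)] Start ARW on $\Z^d$ with independent Poisson$(\rho)$ numbers of active particles, and let $u(t,0)$ be the number of actions at the origin up to time $t$. For every $v<\Phi(\rho)$ we have $\PP(u(t,0)\ge vt)\to1$ as $t\to\infty$.
\end{itemize}
\end{theorem}

The definition of $\rho_c$ only says that $u(t,0)\to\infty$ when $\rho>\rho_c$. Parts (a) and (c) show that the growth is at least linear, so there is no intermediate phase in which activity persists at a vanishing rate.

We do not prove that $\Phi$ is continuous, or that it is strictly increasing above $\rho_c$. Neither property is needed for Theorem \ref{main1}, since possible jumps are filled in by \eqref{St}.

\medskip

The proof has three ingredients. The first is the embedding of Section \ref{sec:embed}, a pathwise form of Rost's filling scheme \cite{Rost}. Rolla, Sidoravicius and Zindy \cite{RSZ} already used such a scheme to move one ARW configuration below another. We need it to reach the target exactly, with an odometer prescribed to leading order.

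The second ingredient is a pair of finite-size criteria (Sections \ref{sec:final} and \ref{sec:temp}). If a given behavior of the odometer is very likely at one large scale, then it persists at all larger scales after a small change of the density. Multiscale arguments of this kind appear in \cite{ST} for ARW and in \cite{BT} for interfaces, and the gluing of supersolutions by a minimum appears in \cite{DDS}. Defining an effective nonlinearity by testing against paraboloids follows \cite{CSW,PS}.

These criteria leave open a behavior whose probability stays away from both zero and one. The third ingredient, Lemma \ref{lem:ray}, excludes it from the limit. The limiting potential has a second-order Taylor polynomial almost everywhere. At such a point the same behavior must occur in infinitely many disjoint boxes, and this is too unlikely even after a union bound over all points and polynomials.

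\section{Preliminaries}\label{sec:prelim}

Constants $C,c$ depend only on $d$, $\lambda$ and the parameters fixed in the statement at hand. For an integer $r$, let $Q_r(z)=\{x:|x-z|_\infty<r\}$, $\bQ_r(z)=\{x:|x-z|_\infty\le r\}$ and $\p Q_r(z)=\bQ_r(z)\setminus Q_r(z)$. We omit $z$ when $z=0$. Set
\[
Lf(x):=\frac1{2d(1+\lambda)}\sum_{y\sim x}\big(f(y)-f(x)\big),\qquad q(x):=(1+\lambda)|x|^2,\qquad e(r):=\exp(-r^{1/5}).
\]
The operators $L$ and $\cL$ agree on quadratic polynomials, and $Lq=1$.

\subsection{Odometers and comparison}

We use the site-wise construction \cite{RS,Rolla}. The \emph{instructions} $\xi_x(k)$, $k\ge1$, are independent. Each equals $x$ with probability $\lambda/(1+\lambda)$ (a sleep instruction), and is otherwise a uniform neighbor of $x$ (a jump). A \emph{configuration} is an integer-valued function $\sigma$; negative values are allowed. An \emph{odometer} is any $\N$-valued function $u$. Let $\kappa^u(x)=1$ if $u(x)\ge1$ and $\xi_x(u(x))=x$, and let $\kappa^u(x)=0$ otherwise. Define
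\[
\sigma^u(x):=\sigma(x)-u(x)+\sum_y\#\{k\le u(y):\xi_y(k)=x\},\qquad
a^u(x):=\sigma^u(x)\mathbf 1_{\{\sigma^u(x)>\kappa^u(x)\}} .
\]
We call $u$ \emph{stable} at $x$ if $a^u(x)=0$. Directly from the definition,
\begin{equation}\label{mono}
\text{for fixed $u(x)$, the number $a^u(x)$ is non-decreasing in $\sigma(x)$ and in $u(y)$, $y\sim x$.}
\end{equation}

\begin{definition}[Trajectory]
Take rate-one Poisson clocks indexed by $(x,j)$, $j\ge1$, independent of each other and of the instructions. A \emph{trajectory} on $Q=Q_r(z)$ is a right-continuous, non-decreasing family of odometers $u(t,\cdot)$ on $\bQ$ with the following property. For $x\in Q$, the value $u(\cdot,x)$ increases by one when a clock $(x,j)$ rings with $j\le a^{u(t-)}(x)$, and is otherwise constant. No rule is imposed on $\p Q$. For a trajectory on $\T_n$, the rule is imposed at every site.
\end{definition}

Let $\sigma\ge0$. The trajectory on $\T_n$ started from zero realizes ARW with all particles initially active: $\sigma^{u(t)}$ counts the particles and $a^{u(t)}$ counts the active ones. Indeed, a lone particle is asleep exactly when the last instruction used at its site was a sleep instruction. In a cube, the trajectory that starts from zero and vanishes on $\p Q$ is the \emph{killed odometer}. Almost surely it reaches a stable value $W_Q$ in finite time.

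\begin{lemma}[Comparison]\label{lem:comp}
Let $\sigma\le\sigma'$, and use the same instructions and clocks for both.
\begin{itemize}
\item[(a)] Let $u,u'$ be trajectories on $Q$ for $\sigma,\sigma'$ during $[t_0,t_1]$. If $u\le u'$ on $\{t_0\}\times\bQ$ and on $[t_0,t_1]\times\p Q$, then $u\le u'$ on $[t_0,t_1]\times\bQ$.
\item[(b)] If $\sigma\ge0$, then $W_Q$ is bounded above by every odometer that is stable on $Q$ for $\sigma'$.
\end{itemize}
\end{lemma}

\begin{proof}
The order could first be broken only when a clock rings at a site where $u=u'$. By \eqref{mono}, $u'$ then increases whenever $u$ does. Part (b) follows because a stable odometer is a constant trajectory.
\end{proof}

The following is the only result about the phase transition that we use.

\begin{proposition}[\cite{RS,RSZ}]\label{prop:RSZ}
Let $\sigma:\Z^d\to\N$ be a stationary ergodic configuration of active particles with mean $\rho$, independent of the instructions. Then $\sup_rW_{Q_r}(0)$ is almost surely finite if $\rho<\rho_c$, and almost surely infinite if $\rho>\rho_c$.
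\end{proposition}

An \emph{adapted procedure} starts from the zero odometer and uses one instruction at a time. It chooses the next site, or stops, as a function of the instructions already used and of randomness independent of the instructions. If it stops almost surely, its final odometer $w$ is called \emph{adapted}. The instructions \emph{left by $w$}, namely $\xi_x(w(x)+k)$ for $k\ge1$, then have the original law and are independent of the history of the procedure.

We will often use the following observation. If $\kappa^w=0$ on $Q$, then $u\ge0$ is a trajectory for $\sigma^w$ and the instructions left by $w$ exactly when $w+u$ is a trajectory for the original data. The same holds for stability.

\subsection{Eulerian variables}

A \emph{domain of size $r$} is either $V=Q_r(z)$ with $\overline V=\bQ_r(z)$, or $V=\T_r\setminus\{0\}$ with $\overline V=\T_r$. Let $G=G_V$ be the inverse of $-L$ with zero values outside $V$. The standard estimates that we need are collected in Appendix \ref{app}.

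\begin{lemma}[Martingale error]\label{lem:mart}
Let $V$ be a domain of size $r$. For an odometer $w$ on $\overline V$, set $M^w:=-G(\sigma^w-\sigma-Lw)$, so that
\begin{equation}\label{lin}
\sigma^w=\sigma+L(w+M^w)\quad\text{on }V.
\end{equation}
For any adapted procedure, outside an event of probability $Cr^d\exp(-cr^{1/4})$, we have $\|M^w\|_\infty\le r^{7/4}$ at every step at which $\max w\le r^{9/4}$. On the torus, \eqref{lin} also holds at the origin.
\end{lemma}

\begin{proof}
Using an instruction $\xi$ at $y$ changes $M^w(x)$ by $\E G(x,\xi)-G(x,\xi)$. Hence $M^w(x)$ is a martingale, with increments bounded by $Cr$. Its predictable variation is at most
\[
\max w\cdot\sum_y\E\big(G(x,\xi_y(1))-G(x,y)\big)^2=2G(x,x)\max w\le Cr^{13/4}.
\]
Apply \eqref{freedman} and sum over $x$. The last assertion holds because both sides of \eqref{lin} have the same sum over the torus.
\end{proof}

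In the next lemma, $P_t=\exp(tL)$ is the semigroup on the torus or the killed semigroup in the cube.

\begin{lemma}[Heat equation for the odometer]\label{lem:heat}
Fix $T,B>0$. Let $u$ be the odometer of ARW on $\T_r$, or the killed odometer in $Q_r$, started from a deterministic $\sigma\ge0$ with $\int_0^{Tr^2}P_t\sigma\,dt\le Br^2$. Let $s_t:=\sigma^{u(t)}-a^{u(t)}\in\{0,1\}$ mark the sleeping particles, and let $A(t):=\int_0^ta^{u(\tau)}d\tau$. For large $r$, with probability at least $1-e(r)$, for all $t\le Tr^2$,
\[
\|M^{u(t)}\|_\infty\le r^{7/4},\quad\|u(t)-A(t)\|_\infty\le r^{7/4},\quad
\Big\|u(t)-\int_0^tP_{t-\tau}(\sigma-s_\tau)\,d\tau\Big\|_\infty\le r^{15/8}.
\]
\end{lemma}

\begin{proof}
Stop when $\max u$ or $\max A$ first reaches $r^{9/4}-1$. At each site, $u-A$ is a martingale with unit jumps and predictable variation $A$. Thus Lemma \ref{lem:mart} and \eqref{freedman} give the first two bounds up to the stopping time, with the required probability.

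Set $Z=u-A+M^u$, which vanishes on $\p Q_r$ in the case of the cube. By \eqref{lin}, $\p_tA=LA+\sigma-s+LZ$. Duhamel's formula and \eqref{analytic} give
\[
\Big\|A(t)-\int_0^tP_{t-\tau}(\sigma-s_\tau)\,d\tau\Big\|_\infty\le\int_0^t\|LP_{t-\tau}Z(\tau)\|_\infty\,d\tau\le Cr^{7/4}\log r .
\]
This proves the third bound up to the stopping time. It also shows that $u$ and $A$ stay below $(B+1)r^2$, so the stopping time exceeds $Tr^2$.
\end{proof}

\section{Skorokhod embedding of particle configurations}\label{sec:embed}

In this section we show that the unused instructions can be reached from any configuration, at any height compatible with the potentials. We then prove the lemma that converts probability bounds into pointwise statements about a scaling limit.

\subsection{The embedding}

\begin{theorem}[Embedding]\label{thm:embed}
Let $V$ be a domain of size $r$, with $r$ large. Let $\sigma,\sigma'$ be deterministic configurations, and let $\varphi:\overline V\to[2r^{7/4},2r^{17/8}]$ satisfy $\sigma+L\varphi=\sigma'$ on $V$. There is an adapted odometer $w$, depending only on the instructions in $\overline V$, such that with probability at least $1-e(r)$,
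\[
\sigma^w=\sigma'\ \text{ on }V,\qquad \kappa^w=0\ \text{ and }\ |w-\varphi|\le2r^{7/4}\ \text{ on }\overline V .
\]
\end{theorem}

\begin{proof}
Write $R=r^{7/4}$. At each $x\in\overline V\setminus V$, use $\lfloor\varphi(x)\rfloor$ instructions, and continue up to and including the next jump. Then, as long as some $x\in V$ has $\sigma^w(x)>\sigma'(x)$, use an instruction at the first such site in a fixed order. Abort if $\max w$ reaches $\lfloor r^{9/4}\rfloor$.

We work on the event that Lemma \ref{lem:mart} applies and that $w\le\varphi+R$ on $\overline V\setminus V$. The overshoots at these sites are geometric, so this event has probability at least $1-e(r)$. Put $g=w+M^w-\varphi$. Then $Lg=\sigma^w-\sigma'$ on $V$.

At every step, each $x\in V$ with $w(x)>0$ has $\sigma^w(x)\ge\sigma'(x)$, and hence $Lg(x)\ge0$. At all other sites of $\overline V$ we have $g\le R$. The maximum principle gives $g\le R$, so $w\le\varphi+2R$. Therefore the procedure is not aborted.

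At the end, $Lg\le0$ on $V$ and $g\ge0$ on $\overline V\setminus V$. Thus $w\ge\varphi-R>0$ everywhere, which forces $\sigma^w=\sigma'$ on $V$. The last instruction used at $x\in V$ lowered the number of particles there, so it was a jump.
\end{proof}

For $\rho\ge0$ we fix the \emph{reference configuration}
\[
\sigma_\rho(x):=\lfloor\rho(x_1+1)\rfloor-\lfloor\rho x_1\rfloor\ge0 .
\]
Let $\chi_\rho$ be the function of $x_1$ with $\chi_\rho(0)=0$ and $\chi_\rho(k)-\chi_\rho(k-1)=2d(1+\lambda)(\lfloor\rho k\rfloor-\rho k)$. It is Lipschitz uniformly in $\rho$, and
\[
\sigma_\rho=\rho+L\chi_\rho .
\]
We write $u^\rho_r(t,x)$ for the killed odometer of $\sigma_\rho$ in $Q_r$, and $W^\rho_r$ for its final value.

\begin{corollary}\label{cor:embed}
Let $r$ be large, $\rho\ge0$, and let $\sigma$ be a deterministic configuration. Suppose that $\varphi:\bQ_r(z)\to[r^{15/8},r^{17/8}]$ satisfies $\sigma+L\varphi\ge\rho$ on $Q_r(z)$. There is an adapted odometer $w$, depending only on the instructions in $\bQ_r(z)$, such that with probability at least $1-e(r)$,
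\[
|w-\varphi|\le\tfrac12r^{15/8}\ \text{ and }\ \kappa^w=0\ \text{ on }\bQ_r(z),\qquad\sigma^w\ge\sigma_\rho(\cdot-z)\ \text{ on }Q_r(z).
\]
If $\sigma+L\varphi\equiv\rho$, the last inequality is an equality.
\end{corollary}

\begin{proof}
Take $z=0$ and put $f=\sigma+L\varphi-\rho\ge0$. Round the values of $f$ independently and without bias to neighboring integers. Since $\sum_yG(x,y)^2\le Cr^3$, Hoeffding's inequality shows that some outcome $g:Q_r\to\N$ satisfies $\|G(g-f)\|_\infty\le r^{7/4}$. If $f=0$, then $g=0$. Apply Theorem \ref{thm:embed} to the target $\sigma_\rho+g$ and the function $\varphi+\chi_\rho-G(g-f)$.
\end{proof}

By the \emph{copy of $u^\rho_r$ above $w$}, started at a deterministic time $t_0$, we mean the killed odometer of $\sigma_\rho(\cdot-z)$ in $Q_r(z)$ built from the instructions left by $w$ and the clocks after $t_0$. Up to translation it has the law of $u_r^\rho$, and it depends only on the instructions and clocks in $\bQ_r(z)$. Its final value is the copy of $W^\rho_r$ above $w$.

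\subsection{Taylor polynomials of limiting potentials}

From now on a \emph{polynomial} is a function $P(t,x)=vt+P_0(x)$ with $\deg P_0\le2$. It is the \emph{Taylor polynomial} of $H$ at $(t_0,z)$ if $H-P=o(|t-t_0|+|x-z|^2)$ near that point. Given $\Theta>0$, a \emph{cylinder} of radius $\ell$ is a set
\[
\cC(t_0,z,\ell):=[t_0,t_0+\Theta\ell^2]\times\big(z+[-\ell,\ell]^d\big),
\]
and the second factor is its \emph{base}. We write $H_n\Rightarrow H$ if $H_n$ is uniformly within $o(1)$, in probability, of continuous functions that converge in law to $H$ locally uniformly.

\begin{lemma}[No exceptional points]\label{lem:ray}
Let $H_n\Rightarrow H$ on an open set $\Omega\subset\R\times\R^d$. Let $\cP$ be an open set of polynomials, and let $\Theta,\delta,\ell_0>0$ and $\alpha\in(0,1)$. Suppose that for each $P\in\cP$ and each cylinder $\cC\subset\Omega$ of radius $\ell\le\ell_0$ there are events $F_n(P,\cC)$ such that
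\begin{itemize}
\item[(i)] $\PP\big(\{|H_n-P|<\delta\ell^2\text{ on }\cC\}\setminus F_n(P,\cC)\big)\to0$;
\item[(ii)] $\limsup_n\PP(F_n(P,\cC))\le1-\alpha$;
\item[(iii)] finitely many of these events are independent for large $n$ if their bases are disjoint.
\end{itemize}
Then, almost surely, there is no point of $\Omega$ at which $H$ has a Taylor polynomial in $\cP$.
\end{lemma}

\begin{proof}
Let $D$ be the dimension of the space of pairs $(P,y)$ with $y=(t_0,z)$. Choose $\theta\in(0,1)$ so close to one that $\theta^{-3D}(1-\alpha)<1$. Let $\mathbf e_1$ be the first coordinate vector, and set
\[
\ell_j:=\tfrac14(1-\theta)\theta^j,\qquad\cC_j(y):=\cC(t_0,z+\theta^j\mathbf e_1,\ell_j).
\]
For fixed $y$ these cylinders have disjoint bases. It suffices to exclude the pairs in a fixed compact set $\mathcal K\subset\cP\times\Omega$. Let $\mathcal K_J\subset\mathcal K$ be a $\theta^{3J}$-net with at most $C_{\mathcal K}\theta^{-3DJ}$ elements.

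Suppose that $(P,y)\in\mathcal K$ and that $P$ is the Taylor polynomial of $H$ at $y$. Let $(P',y')\in\mathcal K_J$ be nearest to $(P,y)$. For $j\le J$, the cylinder $\cC_j(y')$ lies within parabolic distance $C\theta^j$ of $y$, and $|P-P'|\le C_{\mathcal K}\theta^{3j}$ on it. Hence there is $j_0$, as large as we like, such that for every $J\ge j_0$ some $(P',y')\in\mathcal K_J$ satisfies
\begin{equation}\label{string}
|H-P'|<\delta\ell_j^2\quad\text{on }\cC_j(y')\quad\text{for all }j_0\le j\le J.
\end{equation}

For fixed $(P',y')$, \eqref{string} is an open condition on $H$. By the portmanteau theorem and (i)--(iii), its probability is at most $(1-\alpha)^{J-j_0}$. The sum of these bounds over $\mathcal K_J$ tends to zero as $J\to\infty$. A countable union over $j_0$ finishes the proof.
\end{proof}

In the applications, we associate with the base of $\cC(t_0,z,\ell)$ the lattice cube $\bQ_r(z_n)$, where $z_n=\lfloor nz\rfloor$ and $r=\lfloor\ell n\rfloor-1$. The event $F_n$ will depend only on the instructions and clocks in this cube, which ensures (iii).

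\section{Properties of the final odometer}\label{sec:final}

In this section we show that $W_r^\rho$ has order $r^2$ whenever $\rho>\rho_c$. This auxiliary fact will identify the latent heat. In dimension one it is closely related to the results of \cite{HJJ,For}. We begin with a weak form.

\begin{proposition}\label{prop:static}
For every $\rho>\rho_c$ there are $\delta_0,\alpha\in(0,1)$ such that, for all large $r$,
\[
\PP(\max W^\rho_r\le\delta_0r^2)\le1-\alpha .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: local stable odometers.} Let $0<\beta\le\min(1,\varrho)$ and $b>0$, and consider the configuration $\sigma_{\varrho-\beta}$. For large $r$ and any $z$, with probability at least $\PP(\max W^\varrho_r\le b)-e(r)$ there is an odometer $u_z$, stable on $Q_r(z)$, with
\begin{equation}\label{local}
0\le u_z-\beta q(\cdot-z)\le b+3r^{15/8}\quad\text{on }\bQ_r(z).
\end{equation}
To see this, apply Corollary \ref{cor:embed} to
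\[
\varphi=\beta q(\cdot-z)+2r^{15/8}-\chi_{\varrho-\beta}+\chi_{\varrho-\beta}(z),
\]
for which $\sigma_{\varrho-\beta}+L\varphi\equiv\varrho$, and add to $w$ the copy of $W^\varrho_r$ above it.

\medskip
\emph{Step 2: gluing.} Suppose also that $\beta\ge r^{-1/20}$ and $n\ge r$. We claim that
\begin{equation}\label{glue}
\PP(\max W_n^{\varrho-\beta}>\beta r^2)\le C(n/r)^d\big(\PP(\max W^\varrho_r>\beta r^2/4)+e(r)\big).
\end{equation}
Choose at most $C(n/r)^d$ centers such that each $x\in\bQ_n$ has a center $z$ with $q(x-z)\le r^2/4$. Suppose that \eqref{local} holds with $b=\beta r^2/4$ at all centers. Let $u(x)$ be the minimum of $u_z(x)$ over the centers with $x\in\bQ_r(z)$. Then $u\le\frac34\beta r^2$ on $\bQ_n$, whereas $u_z\ge\beta r^2$ on $\p Q_r(z)$. So a minimizing center has $x\in Q_r(z)$, and \eqref{mono} shows that $u$ is stable on $Q_n$. Lemma \ref{lem:comp}(b) gives \eqref{glue}.

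\medskip
\emph{Step 3: a second trial.} For $\varrho\ge0$, large $n$ and $0<b\le n^2$, we claim that
\begin{equation}\label{square}
\PP(\max W^\varrho_n>2b+3n^{15/8})\le\PP(\max W^\varrho_n>b)^2+2e(n).
\end{equation}
Run the killed odometer until it is stable or its maximum exceeds $b$, and call the result $w_1$. Suppose that its maximum exceeds $b$ and that $\|M^{w_1}\|_\infty\le n^{7/4}$. Conditionally on the past, apply Theorem \ref{thm:embed} to $\sigma^{w_1}$ and the unused instructions, with
\[
\varphi=b+2n^{15/8}-w_1-M^{w_1}.
\]
By \eqref{lin} the target is $\sigma_\varrho$. When the embedding succeeds, it returns an odometer $w$ with $w_1+w\le b+3n^{15/8}$. Adding the independent copy of $W^\varrho_n$ above $w_1+w$ gives a stable odometer. Now \eqref{square} follows from Lemmas \ref{lem:comp}(b) and \ref{lem:mart}.

\medskip
\emph{Step 4: iteration.} Let $\e=\min\{\frac14,\frac15(\rho-\rho_c)\}$ and $\delta_0=\e/4$. For a large integer $r_0\ge\e^{-20}$, set
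\[
r_k=2^{20k}r_0,\quad\e_k=2^{-k}\e,\quad\rho_k=\rho-\sum_{j<k}\e_j,\quad p_k=\PP(\max W^{\rho_k}_{r_k}>\e_kr_k^2/4)+e(r_k).
\]
We have $\e_k\ge r_k^{-1/20}$ and $2\e_kr_k^2+3r_{k+1}^{15/8}\le\e_{k+1}r_{k+1}^2/4$. Thus \eqref{glue} and \eqref{square} give
\[
p_{k+1}\le Bp_k^2+3e(r_{k+1})
\]
for some $B=B(d,\lambda)\ge1$. Put $\alpha=1/(8B)$, and suppose that the proposition fails. Then $r_0$ can be chosen arbitrarily large with $p_0\le1/(4B)$. Induction gives $p_k\le(2B)^{-1}2^{-2^k}$ for all $k$.

\medskip
\emph{Step 5: fixation.} Fix a rational $\rho'\in(\rho-4\e,\rho-3\e)$. Then $\rho'>\rho_c$ and $\rho_k-\rho'\in[\e,4\e]$. Let $m$ be large. For $z\in\Z^d$, let $k(z)$ be the least $k$ with $r_k\ge m+|z|_\infty$, and write $r(z)=r_{k(z)}$. Apply Step 1 in $Q_{r(z)}(z)$ with $\varrho=\rho_k$, $\beta=\rho_k-\rho'$ and $b=\e_kr_k^2/4$, where $k=k(z)$. The probability that some $u_z$ fails to exist is at most
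\[
\sum_{k:\,r_k\ge m}(2r_k+1)^dp_k,
\]
which tends to zero as $m\to\infty$.

Suppose that all $u_z$ exist. If $x\in\p Q_{r(z)}(z)$, then $r(x)\le2^{20}r(z)$. So, for large $m$,
\[
u_x(x)\le\e_{k(x)}r(x)^2<\e r(z)^2\le u_z(x).
\]
As in Step 2, the pointwise minimum of the $u_z$ is a finite odometer that is stable on $\Z^d$ for $\sigma_{\rho'}$. Letting $m\to\infty$, such an odometer exists almost surely. A uniformly chosen translate of the periodic configuration $\sigma_{\rho'}$ is stationary and ergodic with mean $\rho'>\rho_c$. This contradicts Proposition \ref{prop:RSZ} and Lemma \ref{lem:comp}(b).
\end{proof}

\begin{theorem}[Macroscopic odometer]\label{thm:static}
For every $\rho>\rho_c$ there is $c>0$ such that
\[
\PP\big(W^{\rho}_n(x)\ge cn^2\text{ for all }|x|_\infty\le n/2\big)\longrightarrow1.
\]
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:embed} in $Q_n$ with $\sigma=\sigma'=\sigma_\rho$ and $\varphi\equiv n^2$. Let $W$ be the copy of $W_n^\rho$ above the resulting odometer $w_0$. With probability tending to one, $u:=w_0+W$ is stable on $Q_n$ and satisfies $u\ge n^2/2$. The purpose of this lift is to leave room for embeddings below $u$.

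Along the killed odometer $w$ the number of particles is non-negative, so \eqref{lin} gives $w+M^w\le G\sigma_\rho\le Cn^2$. Thus, on the event in Lemma \ref{lem:mart}, the level $n^{9/4}$ is never reached, and
\[
W=G(\sigma_\rho-\nu_n)+O(n^{7/4}),
\]
where $\nu_n\in\{0,1\}^{Q_n}$ is the final configuration. By Lemma \ref{lem:pot}, every subsequence has a further subsequence along which
\[
H_n:=n^{-2}(u+\chi_\rho)(\lfloor n\,\cdot\rfloor)\Rightarrow H=1+\mathcal G(\rho-\nu).
\]
Here $0\le\nu\le1$ is random, and $\mathcal G$ is the Dirichlet inverse of $-\cL$ on $(-1,1)^d$. We regard $H_n$ and $H$ as constant in time.

Fix $\rho'\in(\rho_c,\rho)$, and take $\delta_0,\alpha$ from Proposition \ref{prop:static} for $\rho'$. We apply Lemma \ref{lem:ray} with $\cP=\{P:\rho+\cL P>\rho'\}$, $\Theta=\ell_0=1$ and $\delta=\delta_0/16$. Given $P$ and $\cC(t_0,z,\ell)$, define on $\bQ_r(z_n)$
\[
\varphi:=n^2P(t_0,\cdot/n)-\chi_\rho-2\delta r^2,\qquad\text{so that}\quad\sigma_\rho+L\varphi\ge\rho'.
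\]
If $\min\varphi<r^{15/8}$, let $F_n=\emptyset$. In this case the event $\{|H_n-P|<\delta\ell^2\text{ on }\cC\}$ is incompatible with $u\ge n^2/2$ for large $n$. Otherwise take $w$ from Corollary \ref{cor:embed}, and let $F_n$ be the event that the copy of $W^{\rho'}_r$ above $w$ is at most $\delta_0r^2$. Proposition \ref{prop:static} gives (ii).

To check (i), suppose that $|H_n-P|<\delta\ell^2$ on $\cC$ and that both embeddings succeed. For large $n$ we have $0\le u-w\le4\delta r^2$ on $\bQ_r(z_n)$. The odometer $u-w$ is stable for $\sigma^w\ge\sigma_{\rho'}(\cdot-z_n)$ and the instructions left by $w$. So $F_n$ occurs by Lemma \ref{lem:comp}(b).

Lemmas \ref{lem:ray} and \ref{lem:diff} now give $\nu=\rho+\cL H\le\rho'$ almost everywhere. Hence every limit satisfies $H-1\ge(\rho-\rho')\mathcal G1$, which is bounded below by a positive constant on $[-\frac12,\frac12]^d$.
\end{proof}

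\section{The temperature function}\label{sec:temp}

We now define $\Phi$ as the largest speed that the odometer attains with high probability. We then show that it is enough to observe a speed at a single large scale.

\begin{definition}[Temperature function]\label{def:Phi}
For $\e\in(0,\frac12)$, $\rho\ge0$ and $v>0$, let
\[
\pi(r,\e,\rho,v):=\PP\big(u_r^\rho(\e r^2/v,x)<\e r^2\text{ for some }|x|_\infty\le\e r\big).
\]
The pair $(\rho,v)$ is \emph{attainable} if $\pi(r,\e,\rho,v)\to0$ as $r\to\infty$ for some $\e$. Set
\[
\Phi(\rho):=\sup\big(\{0\}\cup\{v:(\rho',v)\text{ is attainable for some }0\le\rho'<\rho\}\big).
\]
\end{definition}

By construction $\Phi$ is non-decreasing and left-continuous. Note also that $\pi$ is non-decreasing in $v$. The embedding turns this definition into a statement about arbitrary trajectories.

\begin{lemma}\label{lem:test}
Let $r$ be large, $t_0\ge0$, and let $\sigma$ be a deterministic configuration. Suppose that $\psi:\bQ_r(z)\to[2r^{15/8},r^{17/8}]$ satisfies $\sigma+L\psi\ge\rho$ on $Q_r(z)$. Consider the event that every trajectory $u$ on $Q_r(z)$ with $u(t_0,\cdot)\ge\psi$ satisfies
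\[
u(t_0+\e r^2/v,x)\ge\psi(x)+\e r^2-r^{15/8}\quad\text{for all }|x-z|_\infty\le\e r .
\]
This event depends only on the instructions and clocks in $\bQ_r(z)$, and it fails with probability at most $\pi(r,\e,\rho,v)+e(r)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:comp}, the event is decided by the trajectory that starts from $\lceil\psi\rceil$ and is constant on the boundary. This gives the first assertion. Apply Corollary \ref{cor:embed} to $\psi-\frac12r^{15/8}$. If the embedding succeeds, then $\psi-r^{15/8}\le w\le\psi$. By Lemma \ref{lem:comp}, $u-w$ dominates the copy of $u^\rho_r$ above $w$ started at time $t_0$.
\end{proof}

We call this event the \emph{test} of $\psi$ at $(t_0,z)$.

\subsection{A finite-size criterion}

We pass from scale $r$ to scale $n$ by chaining tests. If all failures lie in one slab, we bend the potential so that the density is high there. High density forces motion, because at most one particle sleeps at each site.

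\begin{lemma}[One step]\label{lem:step}
For every $\bar v\ge1$ there are $\e_*>0$ and $r_*$ with the following property. Let $r\ge r_*$, $0<v\le\bar v$, $\rho\ge0$, and
\[
r^{-1/20}\le\e,\gamma\le\e_*,\qquad\gamma^{-2}r\le n\le r^{21/20}.
\]
If $\rho'\ge\rho+13\gamma$ and $0<v'\le(1-\e)(1-2\gamma)v$, then
\[
\pi(n,\gamma,\rho',v')\le\Big(\frac n{\e r}\Big)^{2d+8}\big(\pi(r,\e,\rho,v)^2+e(r)\big).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: high density.} Let $K=\lceil2\bar v\rceil+2$, so that $\sigma_K\equiv K$. By Lemma \ref{lem:heat}, with probability at least $1-e(r)$, the odometer $u^K_r$ stays within $r^{15/8}$ of a function $\tilde u$ up to time $r^2$. This function has zero initial and boundary values and satisfies $\p_t\tilde u-L\tilde u\ge K-1$.

The function $2\bar vt-q(x)$ satisfies the opposite differential inequality. For $t\le\e r^2/\bar v$ it is non-positive on the parabolic boundary, so it lies below $\tilde u$. Hence, for $|x|_\infty\le\e r$,
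\[
u_r^K(\e r^2/\bar v,x)\ge2\e r^2-C\e^2r^2-r^{15/8}\ge\e r^2 .
\]
Therefore
\begin{equation}\label{high}
\pi(r,\e,K,v)\le e(r).
\end{equation}

\medskip
\emph{Step 2: the family of tests.} Let $D$ be the even $C^{1,1}$ function of $x_1$ with
\[
\cL D=K\ \text{ for }|x_1|<5r,\qquad\cL D=-\gamma\ \text{ for }5r<|x_1|<5r(1+K/\gamma),
\]
and $D=0$ for larger $|x_1|$. Then $-Cr^2/\gamma\le D\le0$. A second difference is an average of second derivatives, so $LD\ge-\gamma$ everywhere and $LD=K$ for $|x_1|\le4r$.

We use the configuration $\sigma_{\rho'}$. Set
\[
b=(1-\e)\e r^2,\qquad J=\lceil(1+\gamma)\gamma n^2/b\rceil,\qquad t_j=j\e r^2/v,\qquad\varphi_0=n^2-\chi_{\rho'}.
\]
The assumptions give
\begin{equation}\label{params}
b\le\e r^2-r^{15/8},\qquad Jb\le(1+2\gamma)\gamma n^2,\qquad t_J\le\gamma n^2/v'.
\end{equation}
For $y\in r\Z\cap[-n,n]$ and $0\le j\le J$, define on $\bQ_n$
\[
\psi_{y,j}(x):=\varphi_0(x)+D(x_1-y)-12\gamma q(x)+jb .
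\]
For small $\e_*$ and large $r_*$ these functions take values in $[n^2/2,2n^2]\subset[2r^{15/8},r^{17/8}]$. We have $\sigma_{\rho'}+L\psi_{y,j}\ge\rho$ everywhere, and $\sigma_{\rho'}+L\psi_{y,j}\ge K$ where $|x_1-y|\le4r$.

Consider the tests of $\psi_{y,j}$ at $(t_j,z)$, with parameters $r,\e,v$, for all such $y,j$ and all $z\in\lfloor\e r\rfloor\Z^d$ with $|z|_\infty\le n/2$. Their number is $N\le C(n/(\e r))^{d+3}$. Write $\pi=\pi(r,\e,\rho,v)$. By Lemma \ref{lem:test} and \eqref{high}, outside an event of probability
\begin{equation}\label{fail}
N^2(\pi+e(r))^2+2Ne(r),
\end{equation}
no two tests with $|z-z'|_\infty>2r$ both fail, and no test with $|z_1-y|\le3r$ fails.

In that case there is a value of $y$ for which all tests succeed. Indeed, if some test fails at $z^*$, choose $y$ within distance $r$ of $z_1^*$. A failed test with this $y$ would have $|z_1-y|\le3r$, which is excluded.

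\medskip
\emph{Step 3: chaining.} Fix such a $y$, and let $u$ be any trajectory on $Q_n$ with $u(0,\cdot)\ge\varphi_0$. We show by induction that $u(t_j,\cdot)\ge\psi_{y,j}$ on $\bQ_n$ for $j\le J$. This is clear for $j=0$. If $|x|_\infty>n/2$, then $12\gamma q(x)\ge3\gamma n^2\ge Jb$, so $\psi_{y,j}(x)\le\varphi_0(x)\le u(t_j,x)$ for all $j$. If $|x|_\infty\le n/2$, then $|x-z|_\infty\le\e r$ for one of the centers $z$. The test at $(t_j,z)$ and \eqref{params} then give the step from $j$ to $j+1$.

Finally, apply Corollary \ref{cor:embed} in $Q_n$ to $\varphi_0+\frac12n^{15/8}$, with density $\rho'$. Outside an event of probability $e(n)$, we have $\varphi_0\le w\le\varphi_0+n^{15/8}$, and the sum of $w$ and the copy of $u_n^{\rho'}$ above it is a trajectory. So at time $t_J$, for $|x|_\infty\le\gamma n$, that copy is at least
\[
\psi_{y,J}(x)-w(x)\ge(1+\gamma)\gamma n^2-Cr^2/\gamma-C\gamma^3n^2-n^{15/8}\ge\gamma n^2 .
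\]
Here we used $r^2/\gamma\le\gamma^3n^2$ and $\gamma^2\ge n^{-1/10}$. The lemma follows from \eqref{params} and \eqref{fail}.
\end{proof}

\begin{theorem}[Finite-size criterion]\label{thm:crit}
Let $\bar v\ge1$ and $0<\e\le\min(\e_*,\frac1{10})$. There are $\alpha\in(0,1)$ and $R$ such that the following holds for all $\rho\ge0$ and $0<v\le\bar v$. If $\pi(r,\e,\rho,v)\le\alpha$ for one $r\ge R$, then $(\rho+26\e,(1-7\e)v)$ is attainable.
\end{theorem}

\begin{proof}
Start from $(r_0,\rho_0,v_0)=(r,\rho,v)$, and set $\e_k=2^{-k}\e$ and
\[
r_{k+1}=\lceil\e_{k+1}^{-2}\rceil r_k,\qquad\rho_{k+1}=\rho_k+13\e_{k+1},\qquad v_{k+1}=(1-\e_k)^2v_k .
\]
Then $r_k\ge2^{k^2}r$, $\rho_k\le\rho+13\e$ and $v_k\ge(1-4\e)v$. If $R$ is large, then $\e_{k+1}\ge r_k^{-1/20}$ and $r_{k+2}\le r_k^{21/20}$ for all $k$. For $\pi_k=\pi(r_k,\e_k,\rho_k,v_k)$, Lemma \ref{lem:step} gives
\[
\pi_{k+1}\le\e_k^{-C}\big(\pi_k^2+e(r_k)\big).
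\]
Choose $\alpha$ so that $\alpha\,\e_k^{-C}2^{(k+1)^2-2k^2}\le\frac12$ for all $k$. Then enlarge $R$ so that $\e_k^{-C}e(r_k)\le\frac12\alpha2^{-(k+1)^2}$ for all $k$. By induction, $\pi_k\le\alpha2^{-k^2}$.

For $r_{k+1}\le n\le r_{k+2}$, apply Lemma \ref{lem:step} once more, from $(r_k,\e_k)$ to $(n,\e)$. This yields
\[
\pi\big(n,\e,\rho+26\e,(1-7\e)v\big)\le\e_k^{-C'}\big(\pi_k^2+e(r_k)\big),
\]
and the right side tends to zero as $k\to\infty$.
\end{proof}

\subsection{Identification of the latent heat}

\begin{theorem}\label{thm:Phi}
We have $\Phi(\rho)\le\rho$, and $\Phi(\rho)>0$ if and only if $\rho>\rho_c$. Moreover, Theorem \ref{main2}(c) holds.
\end{theorem}

\begin{proof}
In $Q_r$ we have $\int_0^tP_\tau\sigma_\rho\,d\tau\le\rho t+2\|G(\sigma_\rho-\rho)\|_\infty\le\rho t+Cr$. By Lemma \ref{lem:heat}, every attainable pair $(\rho,v)$ has $v\le\rho$. Hence $\Phi(\rho)\le\rho$.

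Next, let $(\rho',v')$ be attainable with parameter $\e$, and let $\rho>\rho'$. Let $\sigma$ be i.i.d.\ Poisson$(\rho)$, and condition on $\sigma$. By the law of large numbers and Lemma \ref{lem:pot}, almost surely $g_r:=G_{Q_r}(\sigma-\rho)$ satisfies $\|g_r\|_\infty=o(r^2)$. Apply Theorem \ref{thm:embed} in $Q_r$ with $\sigma'=\sigma$ and $\varphi\equiv r^2$. When it succeeds, the resulting odometer $w$ lies above
\[
\psi:=r^2+g_r-\|g_r\|_\infty-r^{15/8},
\]
and $w-\psi=o(r^2)$. Note that $\sigma+L\psi=\rho>\rho'$. Build the killed odometer $u_r$ of $\sigma$ from the instructions left by $w$. Lemma \ref{lem:test}, applied to the trajectory $w+u_r$, gives
\[
u_r(\e r^2/v',0)\ge\e r^2-o(r^2)
\]
with probability tending to one. By Proposition \ref{prop:RSZ}, this is impossible if $\rho<\rho_c$. So $\Phi=0$ on $[0,\rho_c)$, and $\Phi(\rho_c)=0$ by left-continuity. The odometer on $\Z^d$ is non-decreasing in time and stochastically dominates $u_r$. Taking the largest $r$ with $\e r^2/v'\le t$ proves Theorem \ref{main2}(c).

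Finally, let $\rho>\rho'>\rho_c$. Take $\bar v=1$, and choose $\e$ as in Theorem \ref{thm:crit}, so small that $\rho'+26\e<\rho$ and that $\e$ is below the constant of Theorem \ref{thm:static} for $\rho'$. With $\alpha,R$ from Theorem \ref{thm:crit}, there is $r\ge R$ such that
\[
\lim_{v\downarrow0}\pi(r,\e,\rho',v)=\PP\big(W_r^{\rho'}(x)<\e r^2\text{ for some }|x|_\infty\le\e r\big)<\alpha .
\]
Since $\alpha$ and $R$ do not depend on $v$, the criterion applies for some $v>0$. Hence $\Phi(\rho)>0$.
\end{proof}

\section{Connection to the Stefan problem}\label{sec:stefan}

In this section we pass to the limit in the potential flow of ARW on the torus, and identify the relation between its time derivative and its Laplacian. We fix $T>0$ and work under Assumption \ref{ass}.

\begin{definition}[Weak solution]
A weak solution of \eqref{St} with initial data $\mu$ is a pair of non-negative functions $h,\eta\in L^2((0,T)\times\T)$ such that $\Phi(h)\le\eta\le\Phi(h+)$ almost everywhere and
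\[
h(t,\cdot)=\mu+\cL\int_0^t\eta(\tau,\cdot)\,d\tau
\]
in the sense of distributions. This formula defines $h(t,\cdot)$, as a measure, for every $t\in[0,T]$.
\end{definition}

\begin{lemma}[Uniqueness]\label{lem:unique}
Two weak solutions with the same initial data have the same enthalpy.
\end{lemma}

\begin{proof}
This is the classical energy argument. Put $Y=\int_0^t(\eta-\eta')$. Both $\p_tY$ and $\cL Y=h-h'$ are in $L^2$, and $Y(0)=0$. By the monotonicity of $\Phi$,
\[
\frac1{4d(1+\lambda)}\int_\T|\nabla Y(t)|^2=-\int_0^t\!\!\int_\T(h-h')(\eta-\eta')\le0 .
\]
Hence $h-h'=\cL Y=0$.
\end{proof}

\subsection{Potential flow}

Let $m_n$ be the mean of $\sigma_n$, and let $m=\int_\T\mu$. Let $\Psi_n$ and $\Psi$ be the mean-zero solutions of
\[
L\Psi_n=\sigma_n-m_n,\qquad\cL\Psi=\mu-m .
\]
By Lemma \ref{lem:pot}, $n^{-2}\Psi_n(\lfloor n\,\cdot\rfloor)\to\Psi$ uniformly.

As in Theorem \ref{thm:static}, we first lift the system. Apply Theorem \ref{thm:embed} on $\T_n\setminus\{0\}$ with $\sigma=\sigma'=\sigma_n$ and $\varphi\equiv n^2$, and call the result $w_0$. If the embedding succeeds, then $\sigma_n^{w_0}=\sigma_n$ also at the origin, by conservation of mass. We realize ARW with the instructions left by $w_0$, and denote its odometer by $u_n$. With probability tending to one, $\hat u_n:=w_0+u_n$ is a trajectory for $\sigma_n$ and the original instructions, and $\hat u_n\ge n^2/2$. The \emph{potential flow} is
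\[
H_n(t,x):=n^{-2}\big(\hat u_n(n^2t,\lfloor nx\rfloor)+\Psi_n(\lfloor nx\rfloor)\big).
\]

\begin{lemma}[Compactness]\label{lem:compact}
Every subsequence has a further subsequence along which $H_n\Rightarrow H=1+U+\Psi$ on $[0,T]\times\T$, where
\[
\p_tU-\cL U=\mu-s,\qquad U(0,\cdot)=0,
\]
for a random function $0\le s\le1$. Set $h:=m+\cL H$ and $\eta:=\p_tH$. Then $h$ and $\eta$ are non-negative, belong to every $L^p$ with $p<\infty$, and satisfy $h=\eta+s=\mu+\cL\int_0^t\eta$. Jointly with $H_n$, the empirical measure of the particles converges in law to $h$, uniformly in time, and the space-time measure of the active particles converges in law to $\eta$.
\end{lemma}

\begin{proof}
The rescaled indicators of the sleeping particles lie in a weak-$*$ compact metrizable set, so they converge in law along a subsequence. By Lemmas \ref{lem:heat} and \ref{lem:pot}, the rescaled functions $n^{-2}u_n$ and $n^{-2}\int_0^{n^2t}a_n$ both converge to $U$. This gives the convergence of $H_n$ and of the active particles.

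For smooth $f$, put $f_n=f(\cdot/n)$. By \eqref{lin},
\[
\sum_x\sigma_n(t,x)f_n(x)=\sum_x\sigma_n(x)f_n(x)+\sum_x\big(u_n(t,x)+M^{u_n(t)}(x)\big)Lf_n(x).
\]
After rescaling, the right side converges to $\int\mu f+\int U\cL f$, uniformly in time. Since the mass is conserved, the convergence extends to continuous $f$. The integrability follows from Lemma \ref{lem:diff}.
\end{proof}

We fix such a subsequence. By Lemma \ref{lem:diff}, almost surely $H$ has a Taylor polynomial $P$ at almost every point, and there $(h,\eta)=(m+\cL P,\p_tP)$. The arguments below are local, so we work in a coordinate chart of $\T$.

\subsection{Identification of the temperature}

The lower bound on $\eta$ follows from the definition of $\Phi$. The upper bound uses both the finite-size criterion and Lemma \ref{lem:ray}.

\begin{proposition}\label{prop:lower}
Almost surely, $\eta\ge\Phi(h)$ almost everywhere.
\end{proposition}

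\begin{proof}
The supremum defining $\Phi$ can be restricted to a countable set of attainable pairs. So it suffices to fix an attainable pair $(\rho,v)$, with parameter $\e$, and to exclude Taylor polynomials with $m+\cL P>\rho$ and $\p_tP<v$.

Suppose that $H$ has such a polynomial at $(t_0,z)$, with $0<t_0<T$. Let $\beta=\frac\e3(1-\p_tP/v)>0$ and $S=P(t_0,\cdot)-\beta\ell^2$. For small $\ell$ we have
\begin{gather}
m+\cL S>\rho,\qquad S-\Psi>\tfrac12\ \text{ on }z+[-\ell,\ell]^d,\label{det}\\
H(t_0,\cdot)>S\ \text{ on }z+[-\ell,\ell]^d,\qquad H(t_0+\e\ell^2/v,z)<S(z)+(\e-\beta)\ell^2 .\label{bad}
\end{gather}
All inequalities are strict. Hence they also hold for some rational $t_0,z,\ell$ and $\beta>0$, and some quadratic $S$ with rational coefficients.

Fix such rational data satisfying \eqref{det}. For large $n$, the function $\psi=n^2S(\cdot/n)-\Psi_n$ satisfies the hypotheses of Lemma \ref{lem:test} on $\bQ_r(z_n)$, because $\sigma_n+L\psi=m_n+\cL S$. Its test at $(n^2t_0,z_n)$ succeeds with probability tending to one. Applying the test to $\hat u_n$, we see that $H_n$ satisfies \eqref{bad} with probability tending to zero. Since \eqref{bad} is an open condition, $H$ satisfies it with probability zero. There are countably many choices of the data, so the proof is complete.
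\end{proof}

\begin{proposition}\label{prop:upper}
Almost surely, $\eta\le\Phi(h+)$ almost everywhere.
\end{proposition}

\begin{proof}
Fix $\rho\ge0$ and $v>\Phi(\rho+)$. We find a neighborhood of $(\rho,v)$ that almost surely contains no pair $(m+\cL P,\p_tP)$ arising from a Taylor polynomial of $H$. Countably many such neighborhoods cover $\{(\rho,v):\rho\ge0,\ v>\Phi(\rho+)\}$, so this suffices.

Let $\bar v=\max(v,1)$, and choose $\e$ as in Theorem \ref{thm:crit}, so small that $\Phi(\rho+31\e)<(1-9\e)v$. Put $\rho'=\rho+4\e$ and $v'=(1-2\e)v$. The pair $(\rho'+26\e,(1-7\e)v')$ is not attainable. By Theorem \ref{thm:crit},
\begin{equation}\label{notsure}
\pi(r,\e,\rho',v')>\alpha\quad\text{for all large }r .
\end{equation}
We apply Lemma \ref{lem:ray} with $\Theta=\e/v'$, $\delta=\e^3$, $\ell_0=\frac14$ and
\[
\cP=\{P:|m+\cL P-\rho|<\e,\ |\p_tP-v|<\e v\}.
\]

Given $P\in\cP$ and $\cC=\cC(t_0,z,\ell)$, let $\beta_n=\rho'-m_n-\cL P$. For large $n$ we have $3\e\le\beta_n\le5\e$. Define on $\bQ_r(z_n)$
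\[
\psi:=n^2P(t_0,\cdot/n)-\Psi_n,\qquad\varphi:=\psi+\beta_nq(\cdot-z_n)+2\delta r^2 .
\]
Then $\sigma_n+L\varphi\equiv\rho'$, and $\varphi\le r^{17/8}$ for large $n$. If $\min\varphi<r^{15/8}$, let $F_n=\emptyset$. In this case the event $\{|H_n-P|<\delta\ell^2\text{ on }\cC\}$ is incompatible with $\hat u_n\ge n^2/2$ for large $n$.

Otherwise, take $w$ from Corollary \ref{cor:embed}, and let $u'$ be the copy of $u_r^{\rho'}$ above $w$, started at time $n^2t_0$. Put $t_1=n^2t_0+\e r^2/v'$, and let
\[
F_n:=\{u'(t_1,x)\ge\e r^2\text{ for all }|x-z_n|_\infty\le\e r\}.
\]
Condition (ii) follows from \eqref{notsure}.

To check (i), suppose that $|H_n-P|<\delta\ell^2$ on $\cC$, and that both embeddings succeed. On $[n^2t_0,t_1]\times\bQ_r(z_n)$ we then have
\[
|\hat u_n(t,x)-\psi(x)-(t-n^2t_0)\p_tP|\le(\delta+o(1))r^2,\qquad|w-\varphi|=o(r^2).
\]
By the choice of $\cP$ and $v'$,
\[
(1+\e)\e r^2\le(t_1-n^2t_0)\p_tP\le2\e r^2 .
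\]
It follows that $\hat u_n\le w$ at time $n^2t_0$. Since $\beta_nq(\cdot-z_n)\ge3\e r^2$ on $\p Q_r(z_n)$, we also have $\hat u_n\le w$ there until time $t_1$. Now $w+u'$ is a trajectory, so Lemma \ref{lem:comp} gives $\hat u_n\le w+u'$. For $|x-z_n|_\infty\le\e r$ this yields
\[
u'(t_1,x)\ge(1+\e)\e r^2-5d(1+\lambda)\e^3r^2-4\delta r^2\ge\e r^2,
\]
provided that $\e$ was chosen small in terms of $d$ and $\lambda$. Thus $F_n$ occurs, and Lemma \ref{lem:ray} concludes the proof.
\end{proof}

\begin{theorem}[Convergence to the Stefan problem]\label{thm:limit}
Theorem \ref{main1} and Theorem \ref{main2}(b) hold with the function $\Phi$ of Definition \ref{def:Phi}. In addition, $\Phi(\rho)\ge\rho-1$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:compact} and Propositions \ref{prop:lower} and \ref{prop:upper}, every subsequential limit $(h,\eta)$ is almost surely a weak solution of \eqref{St}. By Lemma \ref{lem:unique}, $h$ is deterministic and does not depend on the subsequence. Hence the empirical measures converge in probability along the full sequence. This proves Theorem \ref{main1}.

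If $\mu\equiv\rho$, the constant pair $(\rho,\Phi(\rho))$ is a weak solution. So $h\equiv\rho$, and every limit satisfies $\Phi(\rho)\le\eta\le\Phi(\rho+)$. This gives Theorem \ref{main2}(b). Finally, $\eta=h-s\ge\rho-1$, so $\Phi(\rho+)\ge\rho-1$ for all $\rho\ge0$. Applying this at densities increasing to $\rho$ gives $\Phi(\rho)\ge\rho-1$.
\end{proof}

\appendix

\section{Standard estimates}\label{app}

We use Freedman's inequality \cite{Fr}, in discrete and in continuous time. If $X$ is a martingale with $X_0=0$, jumps bounded by $b$ and predictable variation $\langle X\rangle$, then
\begin{equation}\label{freedman}
\PP\big(|X_t|\ge x\text{ and }\langle X\rangle_t\le y\text{ for some }t\big)\le2\exp\Big(-\frac{x^2}{2(y+bx)}\Big).
\end{equation}

For the following facts about random walk, see \cite{LL}. In a domain of size $r$ we have $G(x,y)\le G(x,x)\le Cr$, since effective resistance is bounded by graph distance. In a cube we also have $\sum_yG(x,y)\le Cr^2$.

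The kernel $p_t$ of $\exp(tL)$ on $\Z^d$ satisfies $\sum_x|\nabla p_t(x)|\le C(1+t)^{-1/2}$. Writing $p_t=p_{t/2}*p_{t/2}$, we obtain
\begin{equation}\label{analytic}
\|LP_tf\|_\infty\le\frac C{1+t}\|f\|_\infty .
\end{equation}
This passes to the torus by periodization, and to the killed semigroup in a cube by odd reflection.

\begin{lemma}[Convergence of potentials]\label{lem:pot}
Identify functions on $\T_n$ with step functions on $\T$. Suppose that $g_n\to g$ weakly in $L^{d+1}(\T)$, and that $s_n\to s$ weak-$*$ in $L^\infty((0,T)\times\T)$. Then, uniformly on $[0,T]\times\T$,
\[
\int_0^tP_{n^2(t-\tau)}\big(g_n-s_n(\tau)\big)\,d\tau\longrightarrow\int_0^t\exp((t-\tau)\cL)\big(g-s(\tau)\big)\,d\tau .
\]
If $g_n$ has mean zero, then $n^{-2}L^{-1}g_n\to\cL^{-1}g$ uniformly. Likewise, if the rescalings of $g_n:Q_n\to\R$ converge to $g$ weakly in $L^{d+1}((-1,1)^d)$, then the rescalings of $n^{-2}G_{Q_n}g_n$ converge uniformly to $\mathcal Gg$.
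\end{lemma}

\begin{proof}
The heat kernel on $\T_n$ at time $n^2\tau$ is at most $Cn^{-d}(1+\tau^{-d/2})$. By H\"older's inequality, $\|P_{n^2\tau}g_n\|_\infty\le C(1+\tau^{-1/2})$. So small values of $t-\tau$ contribute uniformly little. Away from time zero the rescaled kernels converge uniformly, by the local limit theorem. This proves the first assertion.

For the second, write $-L^{-1}=\int_0^\infty P_\tau\,d\tau$ on mean-zero functions, and use the spectral gap $cn^{-2}$ for large times. The third follows from the second by odd reflection.
\end{proof}

The last lemma combines the $L^p$ theory of the heat equation with the pointwise differentiability of parabolic Sobolev functions; see \cite{CFKS,CKS}.

\begin{lemma}\label{lem:diff}
Let $H$ be continuous on an open set, with $\p_tH-\cL H\in L^\infty$ in the sense of distributions. Then $\p_tH$ and $D^2H$ are locally in $L^p$ for every $p<\infty$. At almost every point $H$ has a Taylor polynomial, whose coefficients are the weak derivatives of $H$. On $[0,T]\times\T$, the $L^p$ bounds are global if $\cL H(0,\cdot)\in L^\infty$.
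\end{lemma}

\end{document}
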